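\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\xx}{\mathcal{X}}
\newcommand{\yy}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\WP}{\mathrm{WP}}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{\bf Weil-Petersson completions in K\"ahler-Einstein theory}
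\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
K\"ahler-Einstein metrics of negative scalar curvature with cone-edge
singularities along a divisor vary in moduli, and their moduli spaces
carry a Weil-Petersson metric. We prove that, in every dimension and
for all cone angles $2\pi(1-\alpha)$ with $\alpha\in[0,1)$ rational,
the metric completion of such a moduli space is homeomorphic to the
normalization of its compactification by stable pairs. In particular
the diameter is finite. For $\alpha=0$ this extends Masur's theorem on
Riemann surfaces to all manifolds with ample canonical bundle. We also
bound the distance to a degenerate fibre, at a rate which is optimal
up to a double logarithm.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Let $X$ be a smooth projective variety of dimension $n$ and let $D$ be
a simple normal crossing divisor. Tian \cite{Tian96} proposed to study
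K\"ahler-Einstein metrics on $X\setminus D$ with cone angle
$2\pi(1-\alpha)$ along $D$. Such a metric with negative scalar
curvature exists when $K_X+\alpha D$ is ample \cite{CGP,JMR,GP}.
G.~Di Cerbo and L.~F.~Di Cerbo \cite{DD} characterized the pairs that
have one for all small angles, and proved that these pairs have one
for every $\alpha\in(\frac{n+1}{n+2},1)$. Among the reasons they give
for studying cone-edge metrics are their moduli theory and the
appearance of complete metrics as their limits.

The two themes meet at the boundary of the moduli space. There the
pair degenerates to a stable pair in the sense of Koll\'ar,
Shepherd-Barron and Alexeev, and the metric may develop cusps. The
speed at which the metric varies is measured by the Weil-Petersson
metric. This leads to two problems.

\begin{itemize}
\item Decide whether a degenerating family of K\"ahler-Einstein
metrics travels a finite distance.
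\item Describe the metric completion of the moduli space.
\end{itemize}

We solve both, with no assumption on the degenerations. We call a pair
$(X,\Delta)$ a \emph{cone pair} if $X$ is smooth and projective,
$\Delta=\sum\alpha_iD_i$ has simple normal crossing support and
rational coefficients in $(0,1)$, and $K_X+\Delta$ is ample. The case
$\Delta=0$ is included.

\begin{theorem}\label{th1}
Let $\mm$ be an irreducible subvariety of the coarse moduli space of
stable pairs whose general point is a cone pair, and let
$\overline{\mm}$ be the normalization of its closure. Let $\mm^\circ$
be a sufficiently small dense Zariski open subset of $\mm$. Then the
Weil-Petersson distance on $\mm^\circ$ extends to a distance on
$\overline{\mm}$ which induces the Euclidean topology. Thus
$\mm^\circ$ has finite diameter, and its metric completion is
homeomorphic to $\overline{\mm}$.
\end{theorem}

The theorem applies to every component of the moduli space of
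canonically polarized manifolds. For a family of pairs $(X,D)$
satisfying the criterion of \cite{DD}, it applies to $\alpha D$ for
every rational $\alpha\in(\frac{n+1}{n+2},1)$. The finiteness of the
distance comes with a rate.

\begin{theorem}\label{th2}
Let $(\xx,\Delta)\to S$ be a stable family over a smooth projective
variety, whose general fibre is a cone pair. Fix a Riemannian distance
on $S$. The Weil-Petersson form extends to a positive current on $S$
with continuous local potentials $\Phi$, and the Weil-Petersson
distance extends to a continuous pseudo-distance $d_{\WP}$ on $S$. If
$s$ and $s'$ are at a sufficiently small distance $\delta$, then
\[
|\Phi(s)-\Phi(s')|\leq C\,\frac{(\log|\log\delta|)^2}{|\log\delta|},
\qquad
d_{\WP}(s,s')\leq C\,\frac{\log|\log\delta|}{|\log\delta|^{1/2}}.
\]
\end{theorem}

For a Riemann surface acquiring a node the distance is comparable to
$|\log\delta|^{-1/2}$ \cite{Masur}, so the exponent $\frac12$ cannot
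be improved. We do not know whether the double logarithm is needed.
The constant $C$ depends on the family, and we do not treat irrational
angles or angle zero.

Let us describe the earlier work. For Riemann surfaces, Wolpert
\cite{Wolpert} proved that the Weil-Petersson metric is incomplete,
and the identification of the completion with the Deligne-Mumford
space goes back to Masur \cite{Masur}. Schumacher and Trapani
\cite{ST} studied Riemann surfaces with cone points. In higher
dimension, Tian \cite{Tian93} and Ruan \cite{Ruan} estimated the
metric along certain one-parameter degenerations with normal crossing
or toroidal central fibre, by constructing approximate solutions. For
general degenerations and $\Delta=0$, Song, Sturm and Wang
\cite{SSW1,SSW2}, following \cite{Song}, identified the
Gromov-Hausdorff limits of the fibres and proved that the
Weil-Petersson potential is continuous on the compactification. This
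gives finite volume. It does not give finite distance, since there are
complete K\"ahler metrics on the punctured disc with continuous
potential on the disc. To our knowledge both statements of Theorem
\ref{th1} are new in this generality, already for $\Delta=0$ and $n=2$.

Our proofs use no model for the metric near the singularities. We
present all the fibres as branched covers of one $\pp^n$. Away from
the branch locus, nearby fibres are then \emph{biholomorphic}, so
potentials can be carried from one fibre to another and compared
directly. This gives the modulus of continuity of $\Phi$. An estimate
on complex lines converts it into a bound for the distance. Finally we
show that the fibres, viewed as metric measure spaces, are Lipschitz
functions of the point of $(S,d_{\WP})$, and that such a space
determines the stable pair up to finitely many choices.

Several ingredients have a history. The double logarithmic barrier in
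Proposition \ref{bounds} is that of Di Nezza, Guedj and Guenancia
\cite{DGG}; see \cite{Tang} for refinements. The perturbation of a
potential by a small logarithmic pole is Tsuji's trick. Bounds for
distances from a modulus of continuity of the potential appear in
\cite{Li,GGZ} under a Dini condition, which our modulus does not
satisfy. Definition \ref{adm} is modelled on the Sobolev space of Dinh
and Sibony \cite{DS}. The smoothing of cone metrics with a lower Ricci
bound follows the idea of \cite{CDS}, and Lemma \ref{conv} is a version
of the convexity argument of Cheeger and Colding \cite{CC2}.

Section \ref{KE} defines the Weil-Petersson distance and collects the
analytic results we quote, and Section \ref{AG} collects the algebraic
ones. Section \ref{uniform} contains estimates on the fibres which are
uniform up to the boundary. Theorem \ref{th2} is proved in Section
\ref{finite} and Theorem \ref{th1} in Section \ref{completion}.

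\section{K\"ahler-Einstein metrics in families}\label{KE}

Let $f:\xx\to S^\circ$ be a smooth projective morphism onto a smooth
quasi-projective variety. Let $\Delta$ be a $\qq$-divisor with
relative simple normal crossing support such that every fibre
$(X_s,\Delta_s)$ is a cone pair. A smooth metric on
$K_{\xx/S^\circ}+\Delta$ is a family of volume forms $\mu_s$ with
poles $\prod|z_i|^{-2\alpha_i}$ along $\Delta_s$, and its curvature
$\theta=\ddb\log\mu$ extends to a smooth form on $\xx$. We write
$\theta_u=\theta+\ddb u$ and $V=\int_{X_s}\theta^n$.

\begin{theorem}\label{exist}
\mbox{}
\begin{enumerate}
\item \cite{GP} On $X_s$ there is a unique bounded $\theta$-psh
function $\varphi_s$ such that $\omega_s=\theta_{\varphi_s}$ satisfies
$\omega_s^n=e^{\varphi_s}\mu_s$. Off $\Delta_s$ it is smooth and
$\Ric\omega_s=-\omega_s$. Near $\Delta_s$ the metric is
quasi-isometric to the model with cone angles $2\pi(1-\alpha_i)$.
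\item \cite{Sch,Gue} The functions $\varphi_s$ form a locally bounded
function $\varphi$ on $\xx$, and $\Omega=\theta+\ddb\varphi$ is a
positive current on $\xx$.
\end{enumerate}
\end{theorem}

The energy of a bounded $\theta$-psh function $u$ on $X_s$ is
\[
E(u)=\frac1{n+1}\sum_{j=0}^n\int_{X_s}u\,\theta_u^j\wedge\theta^{n-j}.
\]
It is increasing, it satisfies $E(u+c)=E(u)+cV$, and it is concave:
\begin{equation}\label{concave}
E(u)-E(v)\leq\int_{X_s}(u-v)\,\theta_v^n .
\end{equation}
If $\theta\geq0$ and $\psi\leq0$ is $\theta$-psh, integration by parts
gives the Chern-Levine-Nirenberg inequality
\begin{equation}\label{cln}
\int_{X_s}(-\psi)\,\theta_u^n\leq\int_{X_s}(-\psi)\,\theta^n+nV\osc u .
\end{equation}
See \cite{GZ} for these facts. The \emph{Weil-Petersson form} is the
positive current
\begin{equation}\label{wp}
\omega_{\WP}=\frac{f_*\Omega^{n+1}}{n+1}
=\frac{f_*\theta^{n+1}}{n+1}+\ddb E(\varphi_s).
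\end{equation}

We recall why it has this name. Let $\Omega$ be any smooth closed real
$(1,1)$-form on a family over a disc which restricts to a K\"ahler
form $\omega$ on each fibre. Let $\xi$ be the lift of
$\partial/\partial t$ that is $\Omega$-orthogonal to the fibres. Put
$c=\Omega(\xi,\bar\xi)$, and let $A$ be the restriction of
$\overline\partial\xi$ to the fibres. Then
$f_*\Omega^{n+1}=(n+1)(\int c\,\omega^n)\sqrt{-1}\,dt\wedge d\bar t$,
and Schumacher's identity \cite{Sch,Paun} reads
\begin{equation}\label{schumacher}
(\ddb\log\omega^n)(\xi,\bar\xi)=\Delta_\omega c+|A|^2 .
\end{equation}
When $\Delta=0$ the left side is $c$ and $A$ is the harmonic
Kodaira-Spencer form. So \eqref{wp} is the classical metric
$\int|A|^2\omega^n$, as in \cite{FS}.

The following definition of the distance does not require
$\omega_{\WP}$ to be smooth. We shall see that its local potentials
are continuous, so it can be pulled back to any holomorphic disc.

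\begin{definition}\label{adm}
A continuous real function $g$ on $S^\circ$ is admissible if its
pull-back to every holomorphic disc in $S^\circ$ is in $W^{1,2}_{loc}$
and satisfies
$2\sqrt{-1}\,\partial g\wedge\overline\partial g\leq\omega_{\WP}$. We
set $d_{\WP}(s,s')=\sup|g(s)-g(s')|$, where $g$ runs over the
admissible functions.
\end{definition}

If $\omega_{\WP}$ is a smooth K\"ahler form, the admissible functions
are the locally $1$-Lipschitz ones and $d_{\WP}$ is the Riemannian
distance. The minimum of two admissible functions is admissible.

We need the estimates of Ko{\l}odziej \cite{Kolo}, see also \cite{GZ}.

\begin{theorem}\label{kolo}
Let $(X,\theta)$ be a compact K\"ahler manifold of dimension $n$.
\begin{enumerate}
\item If $H\geq0$, $\int H\theta^n=\int\theta^n$ and
$\int H\log^{n+1}(2+H)\,\theta^n\leq C_0$, then
$\theta_v^n=H\theta^n$ has a continuous solution with $\sup v=0$,
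bounded in terms of $X$, $\theta$ and $C_0$.
\item If $a>0$ and $0\leq H_j\to H\neq0$ in $L^q$ for some $q>1$, then
the bounded solutions of $\theta_{v_j}^n=e^{av_j}H_j\theta^n$ converge
uniformly to that of $\theta_v^n=e^{av}H\theta^n$.
\end{enumerate}
The bounds are locally uniform in smooth families.
\end{theorem}

Next, on a compact Riemannian $m$-manifold with $\Ric\geq-\Lambda$,
the segment inequality \cite{CC1} and Bishop's volume bound give, for
every function $h\geq0$,
\begin{equation}\label{segment}
\iint_{d(x,y)<2}\Big(\int_{\gamma_{xy}}h\Big)\,dx\,dy\leq C(m,\Lambda)\int h .
\end{equation}
Here $\gamma_{xy}$ is the minimal geodesic from $x$ to $y$, which is
unique for almost every pair.

Finally, to a K\"ahler manifold $(U,\omega)$ of volume $V$ we attach a
metric measure space $\mathbf U$. It is the completion of $U$ for the
distance $\bar d=\min(d,1)$, with the measure $\omega^n$. Here $d$ is
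the Riemannian distance, which is infinite between different
components. Removing a proper analytic subset from a connected $U$
does not change $\mathbf U$. The Gromov-Wasserstein distance is
\[
\GW(\mathbf U,\mathbf U')=\inf_q\iint|\bar d(x,y)-\bar d'(x',y')|\,dq(x,x')\,dq(y,y'),
\]
where $q$ runs over the couplings of the two measures. It satisfies
the triangle inequality, and it vanishes exactly when there is a
measure preserving isometry $\mathbf U\to\mathbf U'$; see
\cite{Mem,Sturm}.

\section{Some theorems from algebraic geometry}\label{AG}

We follow the terminology of \cite{K13,K23}. A \emph{stable pair} is a
projective semi-log canonical pair $(X,\Delta)$ with $K_X+\Delta$
ample.

\begin{definition}
A stable family over a normal variety $S$ is a flat projective
morphism $f:\xx\to S$ together with an effective $\qq$-divisor
$\Delta$ with the following properties. The support of $\Delta$
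contains no generic point and no codimension one singular point of a
fibre, the divisor $K_{\xx/S}+\Delta$ is $\qq$-Cartier, and every fibre
is a stable pair.
\end{definition}

Stable families can be pulled back to other normal varieties. Stable
pairs with fixed dimension, volume and coefficients have a projective
coarse moduli space, and we use the following facts from
\cite{KP,K23}.

\begin{theorem}\label{ksba}
\mbox{}
\begin{enumerate}
\item Every closed irreducible subvariety of the moduli space is the
image of a finite morphism from a normal projective variety $S$,
induced by a stable family over $S$.
\item Let $(\xx,\Delta)\to S$ be a stable family with normal general
fibre. If $S$ is smooth and $\Sigma\subset S$ is a simple normal
crossing divisor, then $(\xx,\Delta+f^*\Sigma)$ is log canonical.
\item The automorphism group of a stable pair is finite.
\end{enumerate}
\end{theorem}

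The normalization of a stable pair is the pair $(X^\nu,\Delta^\nu)$,
where $\Delta^\nu$ is the sum of the conductor and the preimage of
$\Delta$.

\begin{corollary}\label{glue}
Up to isomorphism, only finitely many stable pairs have a given
normalization.
\end{corollary}

\begin{proof}
By \cite[Theorem 5.13]{K13} the pair is determined by its
normalization, by the conductor $N\subset\lfloor\Delta^\nu\rfloor$, and
by an involution of the normalization of $N$ which preserves the
different. There are finitely many choices for $N$. With its
different, the normalization of $N$ is a disjoint union of stable
pairs, so it has finitely many involutions.
\end{proof}

We also need toroidalization \cite[Theorem 2.1]{AK},
\cite[Theorem 1.1]{ADK}.

\begin{theorem}\label{toroidal}
Let $\xx\to S$ be a dominant morphism of varieties and let
$Z\subsetneq\xx$ be closed. There are modifications $\yy\to\xx$ and
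$S'\to S$, with $\yy$ and $S'$ smooth, and simple normal crossing
divisors $\Sigma_\yy\subset\yy$ and $\Sigma'\subset S'$, such that the
induced map $(\yy,\Sigma_\yy)\to(S',\Sigma')$ is a toroidal morphism.
Moreover $\Sigma_\yy$ contains the preimage of $Z$, and
$\yy\setminus\Sigma_\yy\to\xx$ is an open embedding.
\end{theorem}

\section{Uniform estimates on the fibres}\label{uniform}

Let $f:(\xx,\Delta)\to S$ be a stable family whose general fibre is a
cone pair. Let $S^\circ$ be a dense Zariski open subset of the smooth
locus of $S$ over which we are in the setting of Section \ref{KE}.
Until further notice $S$ is smooth. Fix $r$ such that
$\LL=\oo_\xx(r(K_{\xx/S}+\Delta))$ is a relatively very ample line
bundle, and fix a point $s_0\in S$.

Shrink $S$ to an affine neighbourhood of $s_0$, and choose general
sections $\sigma_0,\dots,\sigma_n$ of $\LL$. After shrinking again they
have no common zero, and they define a finite morphism
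\[
\pi:\xx\to\pp^n\times S .
\]
The fibre $X_{s_0}$ is reduced, so $\pi$ is \'etale at its generic
points. Hence there is a homogeneous polynomial $P$ of some degree $e$,
with coefficients in $\oo(S)$ and $P_{s_0}\neq0$, such that $\pi$ is
\'etale over $\{P\neq0\}$ and $\pi(\supp\Delta)\subset\{P=0\}$. We put
\[
U=\pi^{-1}\{P\neq0\},\qquad
\mu=\Big(\sum|\sigma_i|^2\Big)^{1/r},\qquad
\psi=\frac1{re}\log|P|^2,
\]
where $|P|$ is the Fubini-Study norm. The curvature $\theta$ of $\mu$
is the pull-back of $\theta_0=\frac1r\omega_{FS}$. So $\theta\geq0$ and
$\theta^{n+1}=0$, and by \eqref{wp}
\[
\Phi(s)=E(\varphi_s)
\]
is a potential for $\omega_{\WP}$. The function $\psi$ is
$\theta$-psh, and $\theta_\psi=0$ on $U$.

We work over a small coordinate ball $B$ centred at $s_0$, on whose
closure $P_s\neq0$, and we put $B^\circ=B\cap S^\circ$. We set
$p=2n+3$ and scale $P$ so that $\psi\leq-2p$. The letter $C$ denotes
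constants that do not depend on $s\in B$. For instance
$\int_{X_s}(-\psi)\theta^n\leq C$.

\begin{lemma}\label{density}
Write $\mu_s=F\theta^n$ on $U$. Then $|\log F|\leq C(-\psi)$, and
$\log F$ is harmonic on every holomorphic disc in $U$ that maps to a
point of $\pp^n$.
\end{lemma}

\begin{proof}
The Jacobian of $\pi$ trivializes the line bundle
$\LL\otimes\pi^*K_{\pp^n}^{-r}$ over $U$. Up to a constant,
$F^{-r/2}$ is the norm of this trivialization for a metric pulled back
from $\pp^n$. The trivialization and its inverse extend to $\xx$ after
multiplication by a power of $P$.
\end{proof}

The next estimate is the place where we use the singularities of the
stable family.

\begin{proposition}\label{volume}
For $s\in B$ and $k\geq1$ we have $\mu_s\{\psi>-k\}\leq Ck^n$.
\end{proposition}

\begin{proof}
By Fatou's lemma it is enough to consider $s$ in a dense Zariski open
set. Apply Theorem \ref{toroidal} with $Z=\xx\setminus U$. Let
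$f':(\xx',\Delta')\to S'$ be the pull-back of the family, so that
$\yy$ is a modification of $\xx'$. The part of $\yy$ over
$\overline B$ is compact, so we may work in a single toroidal chart.
It has coordinates $z_1,\dots,z_{n+\dim S}$ in which the map to $S'$
is given by monomials $t_i=z^{a_i}$. The first $l$ coordinates are
small and define the components $G_1,\dots,G_l$ of $\Sigma_\yy$. The
remaining ones are close to $1$.

For $j\leq l$, let $b_j\geq0$ be the order of $P$ along $G_j$, and let
$c_j$ be the log discrepancy of $G_j$ for
$(\xx',\Delta'+f'^*\Sigma')$. By Theorem \ref{ksba}(2), $c_j\geq0$.
Put $x_j=-\log|z_j|$. Then $|P|$ is comparable to
$e^{-\langle b,x\rangle}$. Also $\mu_s$ is comparable to
$e^{-2\langle c,x\rangle}$ times the measure defined on the fibre by
the relative logarithmic volume form. This last measure is a Haar
measure. Its image under $z\mapsto x$ is a fixed multiple of Lebesgue
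measure on an $n$-dimensional affine space $\{a(x)=\text{const}\}$,
where $a(x)=(\langle a_i,x\rangle)_i$.

Let $J=\{j\leq l: b_j=c_j=0\}$. We claim that $a$ is injective on
$\mathbb R^J$. A vector $x\in\qq^J_{>0}$ defines a monomial valuation
$v_x$, whose centre on $\xx'$ does not depend on $x$. We have
$v_x(P)=0$. So at the generic point of the centre $f'$ is smooth and
$\Delta'=0$, and $f'^*\Sigma'$ has simple normal crossings there. As
$v_x$ has log discrepancy zero for this divisor, it is monomial with
respect to its components. It is therefore determined by the numbers
$v_x(t_i)$, that is, by $a(x)$. The claim follows.

On the part of the affine space where $\langle b+c,x\rangle\leq R$,
with $R\geq1$, the coordinates $x_j$ with $j\notin J$ are bounded by
$CR$. By the claim this part has diameter at most $CR$, hence volume
at most $CR^n$. Since $\psi>-k$ implies $\langle b,x\rangle\leq Ck$,
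the chart contributes at most
$C\sum_{i\geq0}e^{-2i}(Ck+i+1)^n\leq Ck^n$.
\end{proof}

\begin{proposition}\label{bounds}
For $s\in B^\circ$ the following hold.
\begin{enumerate}
\item $-p\log(-\psi)-C\leq\varphi_s\leq C$.
\item $\int_{\{\psi\leq-k\}}\omega_s^n\leq Ck^{-1}\log k$ for $k\geq2$.
\item On each set $\{\psi\geq-k\}$, the metric $\omega_s$ is uniformly
equivalent to $\theta$ and all the derivatives of $\varphi_s$ along
the fibre are bounded, independently of $s$.
\item The function $v=-\log(-\psi)$ satisfies
$\int_{U_s}|\nabla v|^2\omega_s^n\leq C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix a ball in $\pp^n$ on which $|P_s|$ is bounded below for all
$s\in B$. On each sheet over it, $F$ is bounded below and
$\int e^{\varphi_s}\mu_s\leq V$. By the mean value inequality,
$\varphi_s\leq C$ over a smaller ball. The maximum of $\varphi_s$ along
the fibres of $\pi$ is a $\theta_0$-psh function on $\pp^n$ that is
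bounded above on this smaller ball. So it is bounded above on $\pp^n$.

For the lower bound, write $\pi_*\mu_s=G\theta_0^n$ and put
$H=(-\psi)^{-p}G$. Lemma \ref{density} gives
$\log(2+H)\leq C(-\psi)$. We cut $\pp^n$ into the shells
$\{2^j\leq-\psi<2^{j+1}\}$ and use Proposition \ref{volume} to get
\[
\int H\log^{n+1}(2+H)\,\theta_0^n\leq C\sum_j2^{j(n-p+n+1)}\leq C .
\]
The fixed ball shows that $\int H\theta_0^n\geq C^{-1}$. By Theorem
\ref{kolo}(1) there is a continuous $\frac12\theta_0$-psh function $w$
with $-C\leq w\leq0$ and
$(\frac12\theta_0+\ddb w)^n\geq C^{-1}H\theta_0^n$. On $U_s$ we have
\begin{equation}\label{v}
\ddb v=\frac{\theta}{\psi}+\sqrt{-1}\,\partial v\wedge\overline\partial v ,
\end{equation}
so $pv$ is $\frac12\theta$-psh. Hence $u=\pi^*w+pv-C_1$ satisfies
\[
\theta_u^n\geq C^{-1}(-\psi)^{-p}\mu_s\geq e^u\mu_s
\]
if $C_1$ is large. Since $u$ tends to $-\infty$ at the boundary of
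$U_s$, the comparison principle gives $u\leq\varphi_s$.

(2) By (1), on the shell $\{k\leq-\psi\leq2k\}$ we have
$\varphi_s>-C\log k$. So $\omega_s^n=\theta_u^n$ there, where
$u=\max(\varphi_s,-C\log k)$. By \eqref{cln} the shell has mass at most
$Ck^{-1}\log k$. Now sum over $k,2k,4k,\dots$.

(3) Let $T=\tr_{\omega_s}\theta$. It is bounded on $X_s$, by Theorem
\ref{exist}(1). The Chern-Lu inequality for the map to $\pp^n$ gives
$\Delta_{\omega_s}\log T\geq-1-C_0T$ on $U_s$. Put $\kappa=2C_0+2$ and
$Q=\log T-\kappa\varphi_s+\frac\kappa2\psi$. Then
$\Delta_{\omega_s}Q\geq T-1-\kappa n$, and $Q$ attains its maximum in
$U_s$. At that point $T\leq C$, and $\frac12\psi-\varphi_s\leq C$ by
(1). So $Q\leq C$, which bounds $T$ on $\{\psi\geq-k\}$. The equation
$\omega_s^n=e^{\varphi_s}F\theta^n$ gives the opposite bound. The rest
follows from the Evans-Krylov and Schauder estimates.

(4) By \eqref{v}, the function $v$ is $\theta$-psh and
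$\sqrt{-1}\,\partial v\wedge\overline\partial v\leq\theta_v$ on $U_s$.
Moreover $\int_{X_s}\theta_v\wedge\omega_s^{n-1}=V$.
\end{proof}

\section{Finite distance to the boundary}\label{finite}

We keep the notation of Section \ref{uniform}. The first problem of
the Introduction will be reduced to the following one.

\begin{question}\label{q1}
Can the K\"ahler-Einstein potentials of two nearby fibres be compared,
with an error that does not depend on how close they are to being
singular?
\end{question}

Let $s,s'\in B$ be at a small distance $\delta$, and let
$k=|\log\delta|/(re)$. Consider the compact set
\[
K=\{\psi\geq-k\}=\{|P_s|\geq\delta^{1/2}\}\subset X_s .
\]
Let $T$ be the disc of radius $c\delta^{1/2}$ centred at $s$ in the
complex line through $s$ and $s'$. For a small uniform $c>0$ we have
$|P|\geq\frac12\delta^{1/2}$ on $\pi(K)\times T$. The covering $\pi$ is
trivial in the direction of $T$. So we obtain a biholomorphism $\tau$
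from a neighbourhood of $K$ onto an open subset of $X_{s'}$, which
commutes with the maps to $\pp^n$. In particular
$\tau^*\theta=\theta$. Lemma \ref{density} and the gradient estimate
for harmonic functions on $T$ give, on $K$,
\begin{equation}\label{tau}
\Big|\log\frac{\tau^*\mu_{s'}}{\mu_s}\Big|\leq Ck\delta^{1/2},
\qquad|\psi\circ\tau-\psi|\leq1 .
\end{equation}

\begin{proposition}\label{compare}
If $s,s'\in B^\circ$, then
\[
\varphi_s-\varphi_{s'}\circ\tau\leq C\,\frac{\log k}{k}\,(-\psi)\ \text{ on }K,
\qquad
\Phi(s)-\Phi(s')\leq C\,\frac{(\log k)^2}{k}.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{bounds}(1) there is $M=p\log k+C$ such that
$\varphi_s$ and $\varphi_{s'}$ are at least $-M$ wherever
$\psi\geq-k-1$. Put
\[
\epsilon=\frac{M+C_1}{k},\qquad u=(1-\epsilon)\varphi_s+\epsilon\psi-C_2\epsilon .
\]
We choose $C_1$ so that $u\leq-M-1$ on $\{\psi\leq-k\}$. Since
$\psi-\varphi_s\leq C$, we can choose $C_2$ so that
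$u\leq\varphi_s-(2n+1)\epsilon$. For small $\delta$, \eqref{tau} then
gives
\[
\theta_u^n=(1-\epsilon)^ne^{\varphi_s}\mu_s\geq e^u\,\tau^*\mu_{s'}\quad\text{on }K .
\]
The functions $u$ and $\varphi_{s'}\circ\tau$ are smooth on $K$, and
$u<\varphi_{s'}\circ\tau$ on $\partial K$. By the maximum principle
$u\leq\varphi_{s'}\circ\tau$ on $K$. This is the first assertion.

Since $\theta\geq0$, the function $w=\max(u,-M)$ is $\theta$-psh. It
equals $-M$ outside a compact subset of the interior of $K$. Define
$w'$ on $X_{s'}$ as $w\circ\tau^{-1}$ on $\tau(K)$ and as $-M$
elsewhere. Then $w'$ is $\theta$-psh. The integrals defining $E(w+M)$
and $E(w'+M)$ are supported in $K$ and $\tau(K)$, and $\tau$
identifies them. Therefore
\[
E(w)=E(w').
\]
On $X_s$ we have $\varphi_s-w\leq\varphi_s-u\leq C\epsilon(-\psi)$. So
\eqref{concave} and \eqref{cln} give
\[
E(\varphi_s)-E(w)\leq C\epsilon\int(-\psi)\,\theta_w^n\leq C\epsilon M .
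\]
On $X_{s'}$ we have $w'\leq\max(\varphi_{s'},-M)$. So \eqref{concave}
and Proposition \ref{bounds}(1) give
\[
E(w')-E(\varphi_{s'})\leq\int(-M-\varphi_{s'})_+\,\omega_{s'}^n
\leq C\int_{\{\psi\leq-k\}}\log(-\psi)\,\omega_{s'}^n .
\]
By Proposition \ref{bounds}(2), summed over dyadic shells, the last
integral is at most $Ck^{-1}(\log k)^2$.
\end{proof}

The roles of $s$ and $s'$ can be exchanged. So $\Phi$ is uniformly
continuous on $B^\circ$, with the modulus of Theorem \ref{th2}. It
extends to a continuous function on $B$ with the same modulus. The
extension is psh, because $B\setminus B^\circ$ is analytic. We also
obtain metrics on the boundary fibres.

\begin{corollary}\label{limit}
Let $s\in B$. As $s'\in B^\circ$ tends to $s$, the functions
$\varphi_{s'}\circ\tau$ converge in $C^\infty_{loc}(U_s)$ to a function
$\varphi_s$. The form $\omega_s=\theta_{\varphi_s}$ is a
K\"ahler-Einstein metric on $U_s$ with
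$\omega_s^n=e^{\varphi_s}\mu_s$. It has volume $V$ and satisfies parts
(1) and (4) of Proposition \ref{bounds}.
\end{corollary}

\begin{proof}
Proposition \ref{compare} gives local uniform convergence, and
Proposition \ref{bounds}(3) makes it smooth. No volume is lost, by
Proposition \ref{bounds}(2). Part (4) passes to the limit by Fatou's
lemma.
\end{proof}

\begin{remark}
The lower bound in Proposition \ref{bounds}(1) shows that $\varphi_s$
has finite energy. So $\omega_s$ is the K\"ahler-Einstein metric of
the stable pair constructed by Berman and Guenancia \cite{BG}. We will
not need this.
\end{remark}

We now pass from potentials to distances. In one complex variable
Jensen's formula controls all the scales between $\rho^2$ and $\rho$ at
once. This is why a weak modulus of continuity is enough.

\begin{lemma}\label{line}
Let $\Phi$ be a subharmonic function on a disc, with modulus of
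continuity $\eta(\rho)=C_0(\log|\log\rho|)^2/|\log\rho|$. Let $g$ be
continuous and $W^{1,2}_{loc}$ off a finite set $N$, with
$|\nabla g|^2\leq\Delta\Phi$ there. If $z,z'\notin N$ lie in a fixed
smaller disc and $\delta=|z-z'|$ is small, then
$|g(z)-g(z')|\leq C\eta(\delta)^{1/2}$. The constant depends only on
$C_0$ and the discs.
\end{lemma}

\begin{proof}
The Dirichlet energy of $g$ is finite near $N$, so $g$ is in $W^{1,2}$
across $N$. Let $D_\rho$ be the disc of radius $\rho$ centred at $z$,
and let $m_z(\rho)$ be the mean of $g$ on its boundary. Jensen's
formula on $D_{\sqrt\rho}$ gives
\[
\int_{D_\rho}|\nabla g|^2\leq\int_{D_\rho}\Delta\Phi
\leq\frac{C\eta(\sqrt\rho)}{|\log\rho|}\leq\frac{C\eta(\rho)}{|\log\rho|}.
\]
By the Cauchy-Schwarz inequality,
\[
|m_z(\rho)-m_z(\rho^2)|^2\leq C|\log\rho|\int_{D_\rho}|\nabla g|^2\leq C\eta(\rho).
\]
Summing over $\rho=(2\delta)^{2^j}$ for $j\geq0$, we get
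$|m_z(2\delta)-g(z)|\leq C\eta(\delta)^{1/2}$. The same holds at $z'$.
Finally, the scale invariant Poincar\'e and trace inequalities give
$|m_z(2\delta)-m_{z'}(2\delta)|^2\leq C\int_{D_{4\delta}}|\nabla g|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Cover $S$ by finitely many balls $B$. The statement about $\Phi$ has
been proved. Let $g$ be admissible and let $s,s'\in B^\circ$ be close.
The complex line through them meets $B\setminus B^\circ$ in a finite
set, and Lemma \ref{line} on this line gives
\[
|g(s)-g(s')|\leq C\,\frac{\log|\log\delta|}{|\log\delta|^{1/2}} .
\]
So all admissible functions extend continuously to $S$, with this
common modulus. The formula of Definition \ref{adm} then defines the
extension of $d_{\WP}$.
\end{proof}

\begin{corollary}\label{normal}
If $S$ is only normal and projective, the admissible functions still
extend to an equicontinuous family on $S$.
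\end{corollary}

\begin{proof}
Let $\widetilde S\to S$ be a resolution which is an isomorphism over
$S^\circ$. It is enough to show that an admissible function $g$,
extended to $\widetilde S$, is constant on each fibre $Y$. The fibre
is compact and connected. If we choose $\pi$ over a neighbourhood in
$S$ of the image of $Y$, then $\Phi$ is a continuous psh function near
$Y$. So $\Phi$ is constant on $Y$.

A small holomorphic disc in $Y$ is a limit of translates which meet
$\widetilde S\setminus S^\circ$ in finite sets. On these translates
$\Delta\Phi$ tends weakly to zero, and hence so does $|\nabla g|^2$. So
$g$ is constant on the disc. Any two points of $Y$ are joined by a
chain of such discs.
\end{proof}

\section{The metric completion}\label{completion}

We have shown that every boundary point is at finite distance. The
remaining difficulty is the opposite one.

\begin{question}\label{q2}
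Can two different stable pairs be at Weil-Petersson distance zero?
\end{question}

We return to a smooth base $S$ and to the notation of Section
\ref{uniform}. For $s\in B$, let $\mathbf X_s$ be the metric measure
space attached to $(U_s,\omega_s)$. For $s\in S^\circ$ it does not
depend on $\pi$ or $P$. We will use the cut-off functions
\[
\chi_R=\max\big(0,\min(1,2+v/R)\big),\qquad v=-\log(-\psi).
\]
They have compact support in $U_s$, and they equal $1$ on any given
compact subset for large $R$. By Proposition \ref{bounds}(4) and
Corollary \ref{limit}, $\int|\nabla\chi_R|^2\omega_s^n\to0$ as
$R\to\infty$.

\begin{lemma}\label{conv}
Let $s\in B$, and let $(Y_j,\omega_j)$ be compact K\"ahler
$n$-manifolds of volume $V$ with $\Ric\geq-\Lambda$. Suppose that an
exhaustion of $U_s$ by open sets embeds in the $Y_j$, in such a way
that the metrics converge to $\omega_s$ in $C^0_{loc}$. Then
$\GW(\mathbf Y_j,\mathbf X_s)\to0$.
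\end{lemma}

\begin{proof}
No volume is lost. By dominated convergence it is then enough to show
that $\bar d_j(x,y)\to\bar d(x,y)$ for $x,y\in U_s$. Clearly
$\limsup d_j\leq d$. For the other inequality we may pass to a
subsequence and assume that $d_j(x,y)<1$.

Take balls $B_x,B_y$ of small radius $\rho$ around $x,y$. For $R$
large and then $j$ large, $\chi_R=1$ on these balls and
$\int|\nabla\chi_R|\,\omega_j^n$ is as small as we wish. By
\eqref{segment} there is a minimal geodesic $\gamma$ of $Y_j$ from
$B_x$ to $B_y$ with $\int_\gamma|\nabla\chi_R|<1$. It stays in the
support of $\chi_R$, where the metrics converge uniformly. Hence
$d(x,y)\leq\liminf d_j(x,y)+4\rho$.
\end{proof}

\begin{proposition}\label{lipschitz}
The map $s\mapsto\mathbf X_s$ is well defined and continuous on $S$ for
the distance $\GW$. There is a constant $C$ such that, for every
$s_1\in S$, the function $s\mapsto C^{-1}\GW(\mathbf X_s,\mathbf X_{s_1})$
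is admissible on $S^\circ$.
\end{proposition}

\begin{proof}
We first smooth the metrics in families. Fix an integer $\lambda\geq1$
such that $(\lambda-1)(K_{\xx/S}+\Delta)+\Delta$ is relatively ample
over $S^\circ$. Pull the family back to a small holomorphic disc $T$ in
$B^\circ$, with coordinate $t$. There is a smooth metric on the
$\qq$-line bundle $\oo(\Delta)$ whose curvature $\theta_\Delta$
satisfies
\[
\beta:=\lambda\theta+\theta_\Delta\geq\theta
\]
on the total space. Let $|s_\Delta|^2$ be the squared norm of its
canonical section. Then $\log|s_\Delta|^2$ is $\theta_\Delta$-psh, and
$|s_\Delta|^2\mu$ is a smooth positive volume form on the fibres.

On $U$ the function $\varphi$ is continuous by Corollary \ref{limit},
and $\theta$-psh by Theorem \ref{exist}(2). Let $\varphi^\rho$ be its
mollification in $t$ at scale $\rho$, keeping the point of $\pp^n$
fixed. Over a slightly smaller disc, it is defined where
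$|P|>C\rho$. It is $\theta$-psh, since $\theta$ is pulled back from
$\pp^n$, and it is smooth by Proposition \ref{bounds}(3). Using a
regularized maximum, put
\[
h_\epsilon=\widetilde{\max}\Big\{(1-\epsilon)\big(\lambda\varphi^\rho+\log|s_\Delta|^2\big)+\epsilon\psi,\ -\frac1\epsilon\Big\}.
\]
If $\rho=\rho(\epsilon)$ is small enough, $h_\epsilon$ equals
$-1/\epsilon$ near the edge of the domain of $\varphi^\rho$. We extend
it by this constant. The result is a smooth $\beta$-psh function on
the total space. On each $U_t$ it converges in $C^\infty_{loc}$ to
$\lambda\varphi+\log|s_\Delta|^2$. Since $\varphi$ is bounded over $T$,
we also have $e^{-h_\epsilon}|s_\Delta|^2\leq C_Te^{-\epsilon\psi}$.

By the Aubin-Yau theorem, the equations
\[
\omega_\epsilon^n=e^{(1+\lambda)\varphi_\epsilon-h_\epsilon}|s_\Delta|^2\mu,
\qquad\omega_\epsilon=\theta_{\varphi_\epsilon}|_{X_t},
\]
have smooth solutions, which depend smoothly on $t$. Put
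$\Omega_\epsilon=\theta+\ddb\varphi_\epsilon$ and
$\eta=\beta+\ddb h_\epsilon\geq0$. On the total space,
\begin{equation}\label{twist}
\ddb\log\omega_\epsilon^n=(1+\lambda)\Omega_\epsilon-\eta .
\end{equation}
In particular $\Ric\omega_\epsilon\geq-(1+\lambda)\omega_\epsilon$.

The measures $e^{-h_\epsilon}|s_\Delta|^2\mu$ converge to
$e^{-\lambda\varphi}\mu$ in $L^q$ for some $q>1$. By Theorem
\ref{kolo}, $\varphi_\epsilon\to\varphi$ uniformly on each fibre, with
bounds that are uniform in $t$. Therefore
$\Phi_\epsilon=E(\varphi_\epsilon)$ converges to $\Phi$ in
$L^1_{loc}(T)$. The argument of Proposition \ref{bounds}(3) shows that
$\omega_\epsilon\to\omega_t$ in $C^\infty_{loc}(U_t)$. Let
$\mathbf X_{t,\epsilon}$ be the space attached to
$(X_t,\omega_\epsilon)$. Lemma \ref{conv} gives
$\mathbf X_{t,\epsilon}\to\mathbf X_t$.

We can now prove continuity. Let $s_j\in B^\circ$ tend to $s\in B$.
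Choose $\epsilon_j$ so small that $\mathbf X_{s_j,\epsilon_j}$ is
within $1/j$ of $\mathbf X_{s_j}$, and that the two metrics are within
$1/j$ of each other on $\{\psi\geq-j\}$. By Corollary \ref{limit} and
Lemma \ref{conv}, $\mathbf X_{s_j}\to\mathbf X_s$. Since $S^\circ$ is
dense, $\mathbf X_s$ is independent of all choices and is continuous on
$S$.

Next, apply \eqref{schumacher} to $\Omega_\epsilon$. Integrating over
the fibre and using \eqref{twist}, we get
\begin{equation}\label{A}
\int_{X_t}|A|^2\omega_\epsilon^n\leq(1+\lambda)\int_{X_t}c\,\omega_\epsilon^n
=(1+\lambda)\frac{\partial^2\Phi_\epsilon}{\partial t\,\partial\bar t}.
\end{equation}
Along a segment in $T$, identify the fibres by the flow of the
horizontal lift. This flow preserves $\omega_\epsilon$, because
$\Omega_\epsilon$ is closed. So it preserves the measure and defines a
coupling. The derivative of the Riemannian metric along the flow has
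norm at most $C|A|$. Hence the derivative of $d(x,y)$ is at most
$C\int_{\gamma_{xy}}|A|$ in absolute value, for almost every $(x,y)$.
By \eqref{segment},
\[
\GW(\mathbf X_{t_0,\epsilon},\mathbf X_{t_1,\epsilon})\leq
C\int_{[t_0,t_1]}\|A\|_{L^2(X_t)}\,|dt| ,
\]
where $C$ depends only on $n$, $V$ and $\lambda$.

Together with \eqref{A}, this shows that
$g_\epsilon(t)=\GW(\mathbf X_{t,\epsilon},\mathbf X_{s_1})$ satisfies
$|\nabla g_\epsilon|^2\leq C\Delta\Phi_\epsilon$. The $g_\epsilon$ are
bounded and converge pointwise to
$g(t)=\GW(\mathbf X_t,\mathbf X_{s_1})$. By weak lower semicontinuity,
$g\in W^{1,2}_{loc}$ and $|\nabla g|^2\leq C\Delta\Phi$.
\end{proof}

It remains to see how much of the stable pair is remembered by its
metric measure space.

\begin{proposition}\label{rigid}
Fix $s_1\in S$. The fibres $(X_s,\Delta_s)$ with
$\GW(\mathbf X_s,\mathbf X_{s_1})=0$ fall into finitely many
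isomorphism classes.
\end{proposition}

\begin{proof}
Let $\iota:\mathbf X_s\to\mathbf X_{s'}$ be a measure preserving
isometry. We use primes for the objects attached to $s'$. The set
$W=U_s\cap\iota^{-1}(U_{s'})$ is open and has full measure. By the
Myers-Steenrod theorem, $\iota$ is a smooth isometry on $W$.

The functions $\chi'_R\circ\iota$ are Lipschitz on $U_s$ and vanish
near $U_s\setminus W$. They tend to $1$ on $W$, and their gradients
tend to zero in $L^2$. Multiplying by them, we see that a bounded
section of a bundle on $U_s$ which is parallel, or holomorphic, on $W$
satisfies the same equation weakly on $U_s$. So it extends to a
parallel, or holomorphic, section on $U_s$.

In particular the complex structure of $U_{s'}$ pulls back to a
parallel orthogonal complex structure on $U_s$. There are only
finitely many of these. Indeed, $U_s$ has finitely many components,
and since $\Ric=-\omega_s$ no local de Rham factor is Ricci-flat. The
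factors are therefore inequivalent holonomy representations, and each
has only two invariant complex structures.

For each fibre in the statement, choose an isometry from
$\mathbf X_{s_1}$, and sort the fibres by the complex structure induced
on $U_{s_1}$. There are finitely many classes. Two fibres in the same
class are related by an isometry $\iota$ which is holomorphic on a
dense subset of $W$, hence on $W$. By Corollary \ref{glue} it is enough
to show that such an $\iota$ extends to an isomorphism of the
normalizations $(X_s^\nu,\Delta_s^\nu)$ and
$(X_{s'}^\nu,\Delta_{s'}^\nu)$.

A section $\zeta$ of $\LL^m$ restricts to a pluricanonical form on
$U_s$. Let $|\zeta|$ be its norm for the metric $\mu$. Its norm for the
volume form $\omega_s^n$ is given by
$\|\zeta\|^2=|\zeta|^2e^{-rm\varphi_s}$, and this norm is preserved by
$\iota$. We regard $P'$ as a section of $\LL^e$ on $X_{s'}$, and we let
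$\zeta'\in H^0(X_{s'}^\nu,\LL^m)$.

By Corollary \ref{limit}, $e^{-\varphi_{s'}}\leq C(-\psi')^p$. So
$\|P'\|$ and $\|P'\zeta'\|$ are bounded, and the forms $\iota^*P'$ and
$\iota^*(P'\zeta')$ extend holomorphically to $U_s$. Since
$\varphi_s\leq C$, their norms $|\cdot|$ are bounded as well. So they
extend to sections on the normal variety $X_s^\nu$. Their quotient
$\iota^*\zeta'$ is thus a rational section of $\LL^m$.

We show that it has no poles. From $\|\iota^*P'\|=\|P'\|\circ\iota$ we
get
\[
re\,\psi'\circ\iota=\log|\iota^*P'|^2+re\,(\varphi_{s'}\circ\iota-\varphi_s)
\geq\log|\iota^*P'|^2-C\log(-\psi'\circ\iota)-C .
\]
Hence $-\psi'\circ\iota\leq C(1+|\log|\iota^*P'||)$, and so
\[
|\iota^*\zeta'|^2\leq Ce^{rm(\varphi_s-\varphi_{s'}\circ\iota)}
\leq C\big(1+|\log|\iota^*P'||\big)^{rmp}.
\]
A rational section with logarithmic growth on a normal variety is
regular.

The same argument applies to $\iota^{-1}$. So $\iota^*$ is an
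isomorphism between the section rings of the ample line bundle $\LL$
on the two normalizations, and $\iota$ extends to an isomorphism
$X_s^\nu\to X_{s'}^\nu$. It identifies the sheaves
$\LL=\oo(r(K_{X^\nu}+\Delta^\nu))$ as sheaves of rational
pluricanonical forms. Therefore it identifies the boundaries.
\end{proof}

We can now answer Question \ref{q2} and prove the main theorem.

\begin{proof}[Proof of Theorem \ref{th1}]
By Theorem \ref{ksba}(1) there is a stable family over a normal
projective variety $S$, finite over $\overline{\mm}$, which induces the
given map to the moduli space. Passing to the Galois closure, we may
assume that $\overline{\mm}=S/G$ for a finite group $G$. Choose
$\mm^\circ$ smooth, and so small that its preimage $S^\circ$ is \'etale
over it and is as in Section \ref{uniform}.

The family and its translate by an element of $G$ have isomorphic
fibres with finite automorphism groups. After shrinking $\mm^\circ$,
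they are therefore isomorphic locally in the \'etale topology of
$S^\circ$. So $\omega_{\WP}$ descends to $\mm^\circ$, and the
admissible functions on $\mm^\circ$ are the $G$-invariant admissible
functions on $S^\circ$. By Corollary \ref{normal} they extend to an
equicontinuous family on $\overline{\mm}$. Thus $d_{\WP}$ extends to a
continuous pseudo-distance on $\overline{\mm}$.

Let $s_1,s_2\in S$ lie in different $G$-orbits. Choose a point
$\tilde s_1$ over $s_1$ in a resolution of $S$. By Proposition
\ref{lipschitz}, $g=C^{-1}\GW(\mathbf X_s,\mathbf X_{\tilde s_1})$ is
admissible. By Corollary \ref{normal} it descends to a continuous
function on $S$, and $g(s_1)=0$. By Proposition \ref{rigid} and the
finiteness of $S\to\overline{\mm}$, it has finitely many zeros.

Choose a compact neighbourhood $N$ of $s_1$ which contains no other
zero of $g$ and no point of the orbit of $s_2$. Choose $c>0$ with
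$g>c$ on $\partial N$. The function $g_1$ equal to $\min(g,c)$ on $N$
and to $c$ elsewhere is admissible. Then
$\min_{\gamma\in G}g_1\circ\gamma$ is admissible and invariant. It
takes the value $0$ at $s_1$ and the value $c$ at $s_2$.

So $d_{\WP}$ separates the points of $\overline{\mm}$. A continuous
distance on a compact space induces its topology. Since $\mm^\circ$ is
dense, $\overline{\mm}$ is its completion.
\end{proof}

\end{document}
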